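# Limited independence, the all-ones probability, and the sifting limit in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest probability that $n$ $k$-wise independent bits of mean $p$ are all 1, within an absolute constant factor, for all $n,k,p$. For $p>1/2$ we find the limiting profile of both the largest and the smallest probability in the critical window. This second result allows unequal marginals and weighted independence, so it also applies to the general sieve problem. It shows that the sifting limit in dimension $\kappa$ is
$$\beta_\kappa=2\kappa-(c_*+o(1))(\kappa/3)^{1/3},$$
where $c_*>0$ is defined by an extremal problem for entire functions.

## 1. Previous work and results

### 1.1 The largest probability

Let $M^+(n,k,p)$ and $M^-(n,k,p)$ be the largest and smallest possible probabilities that $n$ $k$-wise independent bits of mean $p$ are all 1. Put $q=1-p$. Benjamini, Gurel-Gurevich and Peled [BGP] proved, for even $k$,
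$$M^+\le \widetilde M:=\frac{p^n}{\mathbb P(\mathrm{Bin}(n,q)\le k/2)}.$$
When $u=(npq-1)/k$ exceeds a large constant, Peled, Yadin and Yehudayoff [PYY] proved
$$M^+\ge \frac ck\exp\left(-Ck\,e^{-\sqrt{\log u\log\log u}}\right)\widetilde M .$$
Berend, Ernst, Kontorovich and Kumar [BEKK] ask for $M^+$ for all parameters, and compute it for $p$ near 0 and near 1. Hermann [H] proved one of their structural conjectures.

**Theorem 1.** There is an absolute constant $c>0$ such that, for all $0\le k\le n$ and $0<p<1$,
$$cU\le M^+(n,k,p)\le U,\qquad U=\frac{p^n}{\max_{0\le j\le k/2}\mathbb P(\mathrm{Bin}(n-k+2j,q)\le j)} .$$
If $k$ is even and $k\le 2(n+1)\min(p,q)$, then also
$$M^+\ge \widetilde M\sqrt{\Big(1-\frac{k}{2(n+1)p}\Big)\Big(1-\frac{k}{2(n+1)q}\Big)}. \tag{1}$$
In particular, $M^+\sim\widetilde M$ for even $k=o(npq)$.

### 1.2 Weighted independence

A *system* is a finite set $I$ with probabilities $q_j=1-p_j\in(0,\frac12]$ and weights $t_j\in(0,1]$. Write $t(S)=\sum_{j\in S}t_j$. Under $\mathbb P$, a random set $A\subseteq I$ contains each $j$ independently with probability $q_j$. Think of $A$ as the set of bits equal to 0. The symbol $\mathbb E$ refers to $\mathbb P$.

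A function of $A$ has *level $s$* if it is a linear combination of indicators $1_{S\subseteq A}$ with $t(S)\le s$. A probability law $\mathbb Q$ has *level $s$* if it agrees with $\mathbb P$ on all such functions. When all $t_j=1$, level $k$ means $k$-wise independence.

Let $M^+(s)$ and $M^-(s)$ be the largest and smallest values of $\mathbb Q(\emptyset):=\mathbb Q(A=\emptyset)$ over laws of level $s$. Put $V=\prod p_j$ and $T=t(A)$.

**Theorem 2.** For every system and every $s\ge0$,
$$\frac1{\inf_{\alpha>0}\mathbb E\,e^{\alpha(s-2T)}}\le\frac{M^+(s)}V\le\frac1{\mathbb P(2T\le s)} .$$

The upper bound is Selberg's sieve [S]. The new lower bound says that this sieve is optimal up to the loss in a Chernoff bound.

### 1.3 The critical window

Let $\phi(\xi)=\mathbb Ee^{i\xi T}$. The first three cumulants of $T$ are
$$\mu=\sum q_jt_j,\qquad \sigma^2=\sum p_jq_jt_j^2,\qquad \tau^3=\sum p_jq_j(p_j-q_j)t_j^3 ,$$
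so $\tau^3\le\sigma^2\le\mu$. A sequence of systems is *regular* if, for some fixed $\eta>0$:

* **(R1)** $\tau\to\infty$, $\tau^3\ge\eta\sigma^2$, and $p_j-q_j\ge\eta$ for all $j$.
* **(R2)** Either all $t_j=1$, or $|\phi(\xi)|\le e^{-\tau^2}$ for $\pi\le\xi\le\tau^2$.

For real $a$, let $\mathcal E_a$ be the class of entire functions $G$, real on $\mathbb R$, with
$$|G(\zeta^2)|\le\big|e^{-a\zeta-2\zeta^3/3}\big|\qquad(\operatorname{Re}\zeta\ge0).$$
Put $\Theta(a)=\sup\{G(0):G\in\mathcal E_a\}$. In Section 4 we show that $\Theta$ is positive, nonincreasing, and tends to 0 at $+\infty$. We also show that $\Theta(a)=1$ exactly when $a\le-c_*$, for a constant
$$0<c_*<1.02 .$$

**Theorem 3.** Take a regular sequence of systems, with levels $s$ such that $(s-2\mu)/\tau\to a\in\mathbb R$.

(a) $M^\pm(s)/V\to1\pm\Theta(a)$.

(b) If $a<-c_*$, then eventually there is a law $\mathbb Q\le2\mathbb P$ of level $s$ with $\mathbb Q(\emptyset)=0$.

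For example, fix $p>1/2$. The least $k$ for which $k$-wise independence forces the all-ones outcome to have positive probability is
$$2nq-(c_*+o(1))\big(npq(p-q)\big)^{1/3}.$$
Also, $M^+(n,k,p)\sim p^n$ if and only if $(k-2nq)/n^{1/3}\to+\infty$.

### 1.4 The sifting limit

Let $\varpi$ denote a prime. A multiplicative function $g$ with $0\le g(\varpi)<1$ has *dimension at most $\kappa$* if, for some $K$,
$$\prod_{w\le\varpi<z}(1-g(\varpi))^{-1}\le\Big(\frac{\log z}{\log w}\Big)^\kappa\Big(1+\frac K{\log w}\Big)\qquad(2\le w<z). \tag{2}$$
Let $P(z)$ be the product of the primes $\varpi<z$ with $g(\varpi)>0$, and let $V(z)=\prod_{\varpi<z}(1-g(\varpi))$.

A *lower bound sieve of level $z^s$* is a real sequence $\lambda_d$, supported on divisors $d\le z^s$ of $P(z)$, such that $\sum_{d\mid n}\lambda_d\le1_{n=1}$ for all $n\mid P(z)$. Define
$$f_\kappa(s)=\inf_g\ \liminf_{z\to\infty}\ \max_\lambda\ \frac1{V(z)}\sum_d\lambda_dg(d),$$
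where $g$ ranges over functions of dimension at most $\kappa$. Define $F_\kappa(s)$ in the same way from upper bound sieves, using $\sup$, $\limsup$ and $\min$. The *sifting limit* is $\beta_\kappa=\inf\{s:f_\kappa(s)>0\}$.

Classically $\beta_{1/2}=1$ and $\beta_1=2$. The question whether $2\kappa$ is the truth for large $\kappa$ goes back to Selberg [S], who proved $\beta_\kappa\le2\kappa+19/36+o(1)$. See [Bl, F] for refinements. To my knowledge, no upper bound better than $2\kappa+O(1)$ was known, and the best lower bound was Brady's $(2/e+o(1))\kappa$ [Br]. Brady also studied Selberg's model problem, which is the Poisson limit with equal weights. He placed its threshold between $2\mu-O(\sqrt\mu)$ and $2\mu-c\mu^{1/3}$.

**Theorem 4.** As $\kappa\to\infty$,
$$\beta_\kappa=2\kappa-(c_*+o(1))(\kappa/3)^{1/3}.$$
Moreover, for fixed $a$ and $s=2\kappa+a(\kappa/3)^{1/3}$,
$$F_\kappa(s)\to1+\Theta(a),\qquad f_\kappa(s)\to1-\Theta(a).$$

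Thus $\beta_\kappa\sim2\kappa$, but $\beta_\kappa<2\kappa$ for all large $\kappa$. We do not have a closed form for $c_*$, and the improved sieve weights come from duality rather than from a formula.

## 2. Proof of Theorem 1

Write $M=M^+$ and let $X\sim\mathrm{Bin}(n,q)$. We use three known facts, all stated in [PYY].

* $M$ is the minimum of $\mathbb Ef(X)$ over polynomials of degree at most $k$ that are nonnegative on $\{0,\dots,n\}$ and have $f(0)=1$.
* For $k=2m$, some minimizer has $2m$ integer roots forming $m$ adjacent pairs (Prékopa [P]).
* For odd $k$, $M(n,k,p)=pM(n-1,k-1,p)$ [BGP].

**A quadratic form.** Let $k=2m\ge2$. The minimizer is $f(x)=R(x)R(x+1)$ with $R$ real of degree $m$. (Brady [Br] uses such a factorization in the Poisson model.) Put $u=\mathbb ER(X)^2$ and $v=\mathbb ER(X+1)^2$.

Apply $R$ to a sum of $n+1$ independent bits of mean $q$. The resulting function has degree at most $m$. Its total influence $\sum_S|S|\widehat R(S)^2$ is therefore at most $m$ times its second moment:
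$$(n+1)pq\,\mathbb E\big(R(X+1)-R(X)\big)^2\le m(pu+qv).$$
The expectation on the left equals $u+v-2M$. Hence
$$2M\ge\Big(1-\frac m{(n+1)q}\Big)u+\Big(1-\frac m{(n+1)p}\Big)v. \tag{3}$$

Let $b_j=\binom nj(q/p)^j$, so that $\sum_{j\le m}b_j=1/\widetilde M$. The Krawtchouk polynomials, defined by $\sum_jK_j(x)w^j=(1-w)^x(1+qw/p)^{n-x}$, are orthogonal for $X$. They satisfy
$$\mathbb EK_j(X)^2=K_j(0)=b_j,\qquad K_j(1)=b_j\Big(1-\frac j{nq}\Big).$$
Expand $R(x)$ and $R(x+1)$ in this basis and apply Cauchy–Schwarz. This gives
$$\widetilde MR(0)^2\le u,\qquad \widetilde MR(1)^2\le v,\qquad \widetilde MR(1)^2\le\Delta^2u,$$
where $\Delta^2=\mathbb E[(1-X/(nq))^2\mid X\le m]$. Since $R(0)R(1)=1$, we get $\sqrt{uv}\ge\widetilde M$ and $\Delta u\ge\widetilde M$. The first of these, with (3) and the AM–GM inequality, proves (1).

**If $m\le np$, then $M\ge c\widetilde M$.** Put $\delta=1-m/(nq)$, and suppose first that $\delta\ge(nq)^{-1/2}$. For $j\le m$ we have $b_{j-1}/b_j\le1-\delta$. So, given $X\le m$, the variable $m-X$ is stochastically dominated by a geometric variable with second moment at most $2/\delta^2$. Therefore
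$$\Delta\le\delta+\frac{\sqrt2}{\delta nq}\le3\delta ,$$
and (3) gives $M\ge\delta u/2\ge\widetilde M/6$.

Otherwise $nq-\sqrt{nq}<m\le np$. Then $p\ge\max(1/n,(1-n^{-1/2})/2)\ge1/4$. It follows that $\mathbb P(X\le m)\ge c$: use the Berry–Esseen theorem if $nq$ is large, and $p^n\ge e^{-4nq}$ if it is not. Hence $M\ge p^n\ge c\widetilde M$.

**Reduction to that case.** Conditioning on one bit gives, for every $k\ge1$,
$$M(n,k,p)\le pM(n-1,k-1,p). \tag{4}$$
Iterating (4) and using $M\le\widetilde M$ proves $M\le U$.

Equality holds in (4) for odd $k$. We claim that it also holds when $k=2m$ and $m>np$. Let $K$ be the Krawtchouk polynomial of degree $m$ for $X'=n-X$. Since $K(1)/K(0)=1-m/(np)<0$, it has a root $x_0\in(0,1)$. With $P(x)=K(x)/(x-x_0)$, orthogonality gives
$$\mathbb E[(1-X')P(X')^2]=(1-x_0)\mathbb EP(X')^2>0 .$$
The polynomial on the left has degree $k-1$ and is nonpositive for $X'\ge1$. So every $k$-wise independent law gives positive probability to the all-zeros outcome.

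By complementary slackness, the minimizer $f$ vanishes at $n$. Write $f(x)=(1-x/n)f_1(x)$. Then
$$\mathbb Ef(X)=p\,\mathbb Ef_1(\mathrm{Bin}(n-1,q))\ge pM(n-1,k-1,p),$$
which proves the claim.

We can thus lower $n$ and $k$ together, without changing $M/p^n$, until $k=2m$ with $m\le np$. There $M\ge c\widetilde M$, trivially so if $m=0$. This proves $M\ge cU$. ∎

## 3. A unimodular product, and the proof of Theorem 2

For a system, put $r_j=q_j/p_j\le1$. Let $y_j=-1$ if $j\in A$, and $y_j=r_j$ otherwise. Then $\mathbb Ey_j=0$. The products $y_S=\prod_{j\in S}y_j$ are orthogonal, have level $t(S)$, and satisfy
$$\mathbb Ey_S^2=y_S(\emptyset)=\mathbb P(S)/V .$$

For $\alpha\ge0$ define, with removable singularities filled in,
$$U_\zeta(A)=\prod_{j\in I}\frac{1+y_je^{(\zeta-\alpha)t_j}}{1+y_je^{-(\zeta+\alpha)t_j}} .$$

**Lemma 5.** If $F$ has level $s$, then $\Psi(\zeta)=e^{-s\zeta}\,\mathbb E[FU_\zeta]$ is holomorphic on $\operatorname{Re}\zeta\ge0$, and $|\Psi|\le\mathbb E|F|$ there.

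*Proof.* Put $w=e^{-\zeta t_j}$ and $c=y_je^{-\alpha t_j}\in[-1,1]$. The $j$-th factor is
$$u_j=\frac1w\cdot\frac{w+c}{1+cw}.$$
Thus $wu_j$ is holomorphic and bounded by 1 on $|w|\le1$. Its expectation vanishes at $w=0$, so Schwarz's lemma gives $|\mathbb Eu_j|\le1$. Also $|u_j|\le e^{t_j\operatorname{Re}\zeta}$. By independence,
$$|\mathbb E[1_{S\subseteq A}U_\zeta]|\le e^{t(S)\operatorname{Re}\zeta},$$
so $\Psi$ is bounded. On the imaginary axis $|U_\zeta|=1$. The Phragmén–Lindelöf principle finishes the proof. ∎

*Proof of Theorem 2.* By linear programming duality, $M^+(s)$ is the minimum of $\mathbb EF$ over nonnegative $F$ of level $s$ with $F(\emptyset)=1$. Taking $F$ proportional to $(\sum_{t(S)\le s/2}y_S)^2$ gives the upper bound.

For the lower bound, take $\zeta=\alpha>0$. Then $U_\alpha(A)=0$ unless $A=\emptyset$, and $U_\alpha(\emptyset)=1/\mathbb Ee^{-2\alpha T}$. Lemma 5 gives $\mathbb EF\ge V/\mathbb Ee^{\alpha(s-2T)}$. ∎

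## 4. The class $\mathcal E_a$

We use the following standard facts about the Airy function. Here $\widehat\Phi(x)=\int\Phi(y)e^{-ixy}dy$ and $\omega=e^{2\pi i/3}$.

* $\widehat{\mathrm{Ai}}(x)=e^{ix^3/3}$.
* $\mathrm{Ai}(u)=-\omega\mathrm{Ai}(\omega u)-\bar\omega\mathrm{Ai}(\bar\omega u)$.
* $\mathrm{Ai}(u)\ll|\exp(-\frac23u^{3/2})|$ for $|\arg u|\le\pi$.
* On $\mathbb R$, $|\mathrm{Ai}|$ is largest at $-1.0187\ldots$, and $\mathrm{Ai}>0$ to the right of that point.

For fixed real $b$, in the closed upper or lower half-plane,
$$\tfrac23(z+b)^{3/2}=\tfrac23z^{3/2}+bz^{1/2}+O(1). \tag{5}$$

**Properties of $\Theta$.** Clearly $\Theta\le1$. The classes $\mathcal E_a$ decrease with $a$ and are compact by Montel's theorem. So the supremum defining $\Theta$ is attained, and $\Theta$ is nonincreasing and upper semicontinuous. Also $\Theta(a)\to0$ as $a\to+\infty$, because $\bigcap_a\mathcal E_a=\{0\}$.

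By (5) and Phragmén–Lindelöf, the function $\mathrm{Ai}(z+a)/\sup_{u\le a}|\mathrm{Ai}(u)|$ lies in $\mathcal E_a$. Hence $\Theta>0$ everywhere, and $\Theta(-1.0187\ldots)=1$.

Suppose that $\Theta(0)=1$, attained by $G$. Then $B(\zeta)=G(\zeta^2)e^{2\zeta^3/3}$ is bounded by 1 in the right half-plane and equals $1+O(\zeta^2)$ near 0. Hopf's lemma, applied to $1-\operatorname{Re}B$, forces $B\equiv1$. This is impossible, since $e^{-2\zeta^3/3}$ is not even. Thus $\{\Theta=1\}=(-\infty,-c_*]$ with $0<c_*<1.02$.

**Smoothing.** Let $\psi$ be the probability density proportional to $e^{-1/(1-v^2)}$ on $(-1,1)$. It is smooth and even, and $\widehat\psi(x)\ll e^{-c\sqrt{|x|}}$. For $G\in\mathcal E_a$ and $\varepsilon>0$, put
$$G_\varepsilon(z)=G(z)\int\psi(v)\cosh(\varepsilon v\sqrt z)\,dv .$$
Then $G_\varepsilon(0)=G(0)$, and $|G_\varepsilon(z)|<1$ for $z<0$.

**Lemma 6.** $G_\varepsilon$ is a Schwartz function on $\mathbb R$, and $\int G_\varepsilon(z)\mathrm{Ai}(z+b)\,dz=0$ for $b\le a-\varepsilon$.

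*Proof.* For every $m$,
$$G_\varepsilon(z)\ll(1+|z|)^{-m}\big|\exp\big(-(a-\varepsilon)z^{1/2}-\tfrac23z^{3/2}\big)\big| .$$
Cauchy's estimates on discs of radius $(1+|z|)^{-1/2}$ give the first claim.

In the closed upper half-plane, $\mathrm{Ai}(\bar\omega u)\ll|\exp(\frac23u^{3/2})|$. By (5), $G_\varepsilon(z)\mathrm{Ai}(\bar\omega(z+b))\ll(1+|z|)^{-2}$ there, so its integral over $\mathbb R$ is zero. The same holds with $\omega$ in place of $\bar\omega$, using the lower half-plane. The identity for $\mathrm{Ai}(u)$ above completes the proof. ∎

## 5. Theorem 3: constructing the laws

Take a regular sequence of systems. Taylor expansion gives
$$\log\phi(\xi)=i\mu\xi-\tfrac12\sigma^2\xi^2-\tfrac i6\tau^3\xi^3+O(\sigma^2\xi^4)\qquad(|\xi|\le1). \tag{6}$$
Put
$$Y=Y(A)=\frac1\tau\sum_{j\in A}t_j(p_j-q_j)\ge0 .$$
The next lemma is a high-dimensional analogue of Selberg's parity example.

**Lemma 7.** Let $\Phi$ be a real Schwartz function such that $\gamma=\Phi*\mathrm{Ai}$ vanishes on $(-\infty,a']$. There are real functions $h$, orthogonal to every function of level $2\mu+a'\tau$, such that
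$$h(A)=(-1)^{|A|}\Phi(Y(A))+o(1)\quad\text{uniformly in }A .$$

*Proof.* The function $\gamma$ is Schwartz, since $\widehat\gamma(x)=\widehat\Phi(x)e^{ix^3/3}$. Take $\alpha=0$ in the definition of $U_\zeta$, and set
$$h(A)=\frac1{2\pi}\int\widehat\gamma(x)\,e^{-2i\mu x/\tau}\,U_{ix/\tau}(A)\,dx .$$
This is real, by conjugate symmetry. If $F$ has level $2\mu+a'\tau$, then, with $\Psi$ as in Lemma 5,
$$2\pi\,\mathbb E[Fh]=\int\widehat\gamma(x)e^{ia'x}\,\Psi(ix/\tau)\,dx .$$
Here $\widehat\gamma(x)e^{ia'x}$ is the value at $\zeta=ix$ of $\int_{a'}^\infty\gamma(b)e^{-(b-a')\zeta}db$. That function is holomorphic and $O((1+|\zeta|)^{-2})$ in the right half-plane. Closing the contour gives $\mathbb E[Fh]=0$.

Direct calculation gives
$$U_{ix/\tau}(A)=(-1)^{|A|}\frac{\phi(x/\tau)}{\phi(-x/\tau)}e^{i\vartheta(x)},$$
where
$$\vartheta(0)=0,\qquad\vartheta'(x)=\frac1\tau\sum_{j\in A}\frac{t_j(p_j-q_j)}{|p_j+q_je^{ixt_j/\tau}|^2}.$$
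By (6) and dominated convergence, uniformly in $A$,
$$(-1)^{|A|}h(A)=\frac1{2\pi}\int\widehat\Phi(x)e^{i\vartheta(x)}dx+o(1).$$
Approximating in $L^1$, we may treat $\widehat\Phi$ as smooth with compact support. On that support, $\vartheta'=Y(1+O(\tau^{-2}))$ and $\vartheta''=O(Y)$.

If $Y\le\tau$, then $\vartheta(x)=xY+o(1)$, and the right side is $\Phi(Y)+o(1)$. If $Y>\tau$, integration by parts shows that the right side is $o(1)$, and $\Phi(Y)=o(1)$ as well. ∎

**Attainment in (a).** Take $G\in\mathcal E_a$ with $G(0)=\Theta(a)$, and let $\Phi(y)=G_\varepsilon(2\varepsilon-y)$. By Lemma 6, Lemma 7 applies with $a'=a+\varepsilon$. So both laws $(1\pm h/\|h\|_\infty)\mathbb P$ eventually have level $s$. Moreover,
$$h(\emptyset)\to G_\varepsilon(2\varepsilon),\qquad \limsup\|h\|_\infty\le\sup_{z\le2\varepsilon}|G_\varepsilon(z)| .$$
Letting $\varepsilon\to0$ gives
$$\liminf M^+(s)/V\ge1+\Theta(a),\qquad\limsup M^-(s)/V\le1-\Theta(a).$$

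**Proof of (b).** Take $G\in\mathcal E_{-c_*}$ with $G(0)=1$. Choose $\varepsilon$ so that $a'=-c_*-\varepsilon>a$, and apply Lemma 7 to $\Phi(y)=G_\varepsilon(-y)$.

Let $A_0$ maximize $|h|$. On $[0,\infty)$, the function $|\Phi|$ has its unique maximum at 0 and tends to 0 at infinity. Hence $Y(A_0)\to0$, and $t(A_0)=o(\tau)$ by (R1).

Put $h_0(A)=h(A\cup A_0)/h(A_0)$, so that $|h_0|\le1=h_0(\emptyset)$. The expectation $\mathbb E[h_01_{S\subseteq A}]$ is a multiple of $\mathbb E[h1_{S\cup A_0\subseteq A}]$. Eventually this vanishes for all $S$ with $t(S)\le s$. The law $\mathbb Q=(1-h_0)\mathbb P$ is as required. ∎

## 6. Theorem 3: the matching bound

Let $\mathbb Q$ be any laws of level $s$, and put $\rho(A)=\mathbb Q(A)/\mathbb P(A)-1$. It remains to show that every limit point $\theta$ of $\rho(\emptyset)$ satisfies $|\theta|\le\Theta(a)$. We do this by extracting from $\rho$ a function $G\in\mathcal E_a$ with $G(0)=\theta$.

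Put $\ell=\sigma^2/\tau^2\asymp\tau$ and $Z=(T-\mu)/\tau$. By Berry–Esseen, the distribution function of $Z/\sqrt\ell$ is within $O(1/\sigma)=o(\ell^{-1/2})$ of the standard normal one.

Fix $R\ge1$. Implied constants may depend on $\eta$, $a$ and the test functions below. Except in Step 2, they may also depend on $R$.

### Step 1. The density is bounded on small sets

Let $|A|\le R^2\ell$, so that $t(A)=O(\tau)=o(\sigma)$. Conditioning $\mathbb Q$ on containing $A$ gives a law of level $s-t(A)$ on $I\setminus A$. The upper bound in Theorem 2 then gives
$$0\le1+\rho(A)\le\frac1{\mathbb P(2T\le s-t(A))}=2+o(1).$$
Hence
$$|\rho(A)|\le1+o(1)\qquad(|A|\le R^2\ell). \tag{7}$$

### Step 2. Test functions

A *test function* is a smooth real function $f$, with support contained in $(-\infty,a/2)$, such that $f'$ has compact support and $\widehat{f'}(x)\ll e^{-c\sqrt{|x|}}$ for some $c>0$. It is a *bump* if $f(-\infty)=0$.

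The transform $\tilde f(\zeta)=\int f(v)e^{\zeta v}dv$, defined for $\operatorname{Re}\zeta>0$, extends meromorphically. Its only possible pole is a simple one at 0, with residue $f(-\infty)$.

Define the Selberg weight
$$L_f=V\sum_Sf(Z(S))\,y_S ,$$
so that $L_f(\emptyset)=\mathbb Ef(Z)$. Eventually $L_{f_1}L_{f_2}$ and $|A|L_f^2$ have level $s$. In particular,
$$\mathbb E[\rho L_{f_1}L_{f_2}]=0. \tag{8}$$

Condition on $j\in A$, which sets $y_j=-1$, and use orthogonality. This gives
$$\mathbb E[|A|L_f^2]=V\sum_jq_j\sum_{S\not\ni j}\mathbb P(S)\big(f(Z(S))-f(Z(S)+t_j/\tau)\big)^2 .$$
The right side is $\ll V\ell\,\mathbb P(|Z|\le C)\ll V\sqrt\ell$. The expectation under $\mathbb Q$ is the same, and $|\rho|\mathbb P\le\mathbb Q+\mathbb P$. So, with $D=V/\sqrt{2\pi\ell}$,
$$\mathbb E\big[|\rho L_{f_1}L_{f_2}|\,;\,|A|>R^2\ell\big]\ll D/R^2. \tag{9}$$

### Step 3. Pointwise asymptotics of $L_f$

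Let $1\le N=|A|\le R^2\ell$, so that $Y=O(1)$. Put
$$x_N=\sqrt{N/\ell},\qquad J_N=\int_0^\infty x^Ne^{-\ell x^2/2}dx,\qquad w_A=\prod_{j\in A}\frac{p_jt_j}\tau,\qquad W(A)=\frac{w_AJ_N}\pi .$$
Let $\nu_N$ be the probability measure $J_N^{-1}x^Ne^{-\ell x^2/2}dx$ on $(0,\infty)$. We claim that, uniformly in $A$,
$$\frac{L_f(A)}{W(A)}=\int\operatorname{Re}\Big[i^N\tilde f(ix)e^{i(x^3/6-xY/2)}\Big]d\nu_N(x)+O(\tau^{-1/2}). \tag{10}$$

By Laplace inversion,
$$L_f(A)=\frac V{2\pi i}\int_{\operatorname{Re}\zeta=1}\tilde f(\zeta)e^{\zeta\mu/\tau}\prod_{j\in I}(1+y_je^{-\zeta t_j/\tau})\,d\zeta .$$
The product vanishes at $\zeta=0$, because $A\ne\emptyset$. We may therefore move to the imaginary axis. With $\xi=x/\tau$, this gives
$$L_f(A)=\frac1\pi\operatorname{Re}\int_0^\infty\tilde f(ix)\Pi(x)\,dx,\qquad \Pi(x)=e^{i\mu\xi}\phi(-\xi)\prod_{j\in A}\frac{p_j(1-e^{-i\xi t_j})}{p_j+q_je^{-i\xi t_j}} .$$

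Suppose $x\le\tau^{1/8}$. The $j$-th factor equals
$$i\xi p_jt_j\exp\big(-i\xi t_j(p_j-q_j)/2+O(\xi^2)\big).$$
Together with (6), the total error in the exponent is $O((x^2+x^4)/\tau)$. Hence
$$\Pi(x)=w_A(ix)^Ne^{-\ell x^2/2}e^{i(x^3/6-xY/2)}\big(1+O(x\tau^{-1/2})\big).$$
Since $x\tilde f(ix)$ is bounded, (10) follows once we show that $x>\tau^{1/8}$ is negligible.

We have $J_N\ge e^{-2\ell}$, and for all $x>0$,
$$|\Pi(x)|\le w_A(x/\eta)^N|\phi(\xi)|,\qquad|\phi(\xi)|\le\exp\Big(-\sum_jp_jq_j(1-\cos\xi t_j)\Big). \tag{11}$$
For $\xi\le\pi$, the last bound is at most $e^{-2\ell x^2/\pi^2}$. So $|\Pi|\le w_Ae^{-3\ell}$ on $[\tau^{1/8},\pi\tau]$. The tail of $\nu_N$ beyond $\tau^{1/8}$ is exponentially small for the same reason. For $x>\pi\tau$ we use (R2).

* If all $t_j=1$, then $|\Pi|$ is even with period $2\pi\tau$, and its integral over a period is $O(w_AJ_N)$. The decay of $\tilde f$ makes the later periods negligible.
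* Otherwise, (R2) gives $|\Pi|\le w_Ae^{-3\ell}$ on $[\pi\tau,\tau^3]$, since $N=O(\tau)$. For $x\ge\tau^3$, the decay of $\tilde f$ gives $(x/\eta)^N|\tilde f(ix)|\le e^{-3\ell}x^{-2}$.

This proves (10). We draw two consequences, using the fact that $\ell x^2/2$ has a Gamma law of shape $(N+1)/2$ under $\nu_N$.

First, if $f_2$ is a bump, then
$$L_{f_1}(A)L_{f_2}(A)\ll W(A)^2. \tag{12}$$
Indeed, the Laurent coefficients of $\tilde f_1$ and $\tilde f_2$ at 0 are real. So for even $N$, both integrands in (10) are $O(1)$. For odd $N$, they are $O(1/x)$ and $O(x)$ respectively. Now use $\int x^{\pm1}d\nu_N\ll x_N^{\pm1}$ and $\tau^{-1/2}\ll x_N\le R$.

Second, fix $\delta>0$. For $x_N\ge\delta$, the measure $\nu_N$ concentrates at $x_N$, and $\int x^{-2}d\nu_N$ is bounded. So, uniformly in this range,
$$\frac{L_f(A)}{W(A)}=\operatorname{Re}\Big[i^N\tilde f(ix_N)e^{i(x_N^3/6-x_NY/2)}\Big]+o(1). \tag{13}$$

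### Step 4. Summing over sets of a given size

Put $\omega_j=p_jq_jt_j^2/\sigma^2$. These numbers sum to 1, and
$$\mathbb P(A)w_A^2=V\ell^N\prod_{j\in A}\omega_j .$$
Now $N$ independent samples from $(\omega_j)$ are distinct with probability $1-O(N^2/\sigma^2)=1-o(1)$. By the duplication formula,
$$m_N:=\sum_{|A|=N}\mathbb P(A)W(A)^2\sim\frac{V\ell^NJ_N^2}{\pi^2N!}=\frac V{2\pi^{3/2}\ell}\cdot\frac{\Gamma(\frac{N+1}2)}{\Gamma(\frac N2+1)} .$$
Consequently
$$m_N\ll D(x_N-x_{N-1}),\qquad\text{and}\qquad m_N\sim\tfrac2\pi D(x_N-x_{N-1})\ \text{ when }N\to\infty. \tag{14}$$

For independent samples, the sum defining $Y$ has mean $x_N^2$ and variance at most $N/\tau^2=o(1)$. So, under the probability weights $\mathbb P(A)W(A)^2/m_N$ on sets of size $N$, we have $Y=x_N^2+o(1)$ in probability. The phase in (13) then becomes $-x_N^3/3$.

### Step 5. The limiting identity

Let $\rho_N$ be the average of $\rho$ under these weights. Consider the two step functions equal to $\rho_N$ and to $(-1)^N\rho_N$ on $(x_{N-1},x_N]$. By (7), we may pass to a subsequence along which $\rho(\emptyset)\to\theta$ and both step functions converge weak-* on every bounded interval. Call the limits $H_0$ and $H_1$. They are real and bounded by 1.

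Let $f_2$ be a bump. Divide (8) by $D$, and split the sum into four parts.

* The empty set contributes $\rho(\emptyset)\sqrt{2\pi\ell}\,\mathbb Ef_1(Z)\,\mathbb Ef_2(Z)$. By Berry–Esseen this tends to $\frac\theta2f_1(-\infty)\tilde f_2(0)$.
* The range $0<x_N<\delta$ contributes $O(\delta)$, by (7), (12) and (14).
* The range $x_N>R$ contributes $O(R^{-2})$, by (9).
* In the remaining range we use (13), Step 4, and $2\operatorname{Re}u\operatorname{Re}v=\operatorname{Re}(u\bar v+uv)$.

Pass to the limit, then let $\delta\to0$ and $R\to\infty$. With the transforms in the integral evaluated at $ix$, we obtain
$$\frac\theta2f_1(-\infty)\tilde f_2(0)+\frac1\pi\int_0^\infty\Big(H_0\operatorname{Re}\big[\tilde f_1\overline{\tilde f_2}\big]+H_1\operatorname{Re}\big[\tilde f_1\tilde f_2e^{-2ix^3/3}\big]\Big)dx=0. \tag{15}$$

### Step 6. Extracting $G$

The function $\psi_{\varepsilon,b}(v)=\varepsilon^{-1}\psi((v-b)/\varepsilon)$ is a bump when $b<a/2-\varepsilon$. Its transform at $ix$ is $\widehat\psi(\varepsilon x)e^{ibx}$.

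Take $f_1=\psi_{1,b+u}$ and $f_2=\psi_{1,b}$ in (15), and let $b\to-\infty$. By the Riemann–Lebesgue lemma,
$$\int_0^\infty H_0(x)\widehat\psi(x)^2\cos(ux)\,dx=0\quad\text{for every }u .$$
The zeros of $\widehat\psi$ are isolated, so $H_0=0$ almost everywhere.

Put $B(ix)=H_1(|x|)e^{i(ax-2x^3/3)}$ for real $x$. Then (15) becomes
$$\theta f_1(-\infty)\tilde f_2(0)+\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\tilde f_1(ix)\tilde f_2(ix)e^{-iax}B(ix)\,dx=0. \tag{16}$$

Taking $f_1=f_2=\psi_{\varepsilon,b}$ shows that the Fourier transform of $\widehat\psi(\varepsilon x)^2B(ix)$ vanishes on $(2\varepsilon,\infty)$. Letting $\varepsilon\to0$, the bounded function $B(ix)$ has spectrum in $(-\infty,0]$. It is therefore the boundary value of a holomorphic function $B$ on $\operatorname{Re}\zeta>0$ with $|B|\le1$.

The function $B(\zeta)e^{-a\zeta-2\zeta^3/3}$ is bounded on bounded sets. Its boundary values $H_1(|x|)$ are real and even. By Schwarz reflection it extends to an even entire function $G(\zeta^2)$, with $G$ real on $\mathbb R$. The bound $|B|\le1$ says exactly that $G\in\mathcal E_a$.

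Finally, choose test functions with $f_1(-\infty)=\tilde f_2(0)=1$. The function $\tilde f_1(\zeta)\tilde f_2(\zeta)e^{-a\zeta}B(\zeta)$ is holomorphic in the right half-plane and $O(|\zeta|^{-2})$ at infinity. At 0 it has at most a simple pole, with residue $G(0)$. So the principal value in (16) is $-\pi G(0)$, and $\theta=G(0)$.

Since $\pm G\in\mathcal E_a$, we get $|\theta|\le\Theta(a)$. This completes the proof of Theorem 3. ∎

## 7. Proof of Theorem 4

Index a system by the primes dividing $P(z)$, with $q_\varpi=g(\varpi)$ and $t_\varpi=\log\varpi/\log z$. For the moment we allow $q_\varpi>1/2$. By linear programming duality, the optimal main terms of upper and lower bound sieves of level $z^s$ are $M^+(s)$ and $M^-(s)$.

Two operations preserve the ratio $\mathbb Q(\emptyset)/V$:

1. Adjoining independent coordinates. This also preserves the level.
2. Deleting a set $I_0$ with $t(I_0)\le s$, by conditioning on $A\cap I_0=\emptyset$. This lowers the level by at most $t(I_0)$.

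Call a system *$\kappa$-good* if:

* all $q_j\le1/4$;
* $\mu,\sigma^2,\tau^3$ are within 1 of $\kappa,\kappa/2,\kappa/3$ respectively;
* $|\phi|\le e^{-\kappa}$ on $[\pi,\kappa]$.

Every sequence of $\kappa$-good systems with $\kappa\to\infty$ is regular. So Theorem 3 holds uniformly over such systems.

Fix $\kappa$ and $g$, and let $z\to\infty$. By (2), $g(\varpi)\to0$. Delete the finitely many primes with $g(\varpi)>1/4$. Their total weight is $o(1)$. For the remaining system, $\max q_jt_j\to0$. Put $\nu_z=\sum_jq_jt_j\delta_{t_j}$.

Suppose first that $\nu_z\to\kappa\,dt$ weakly on $[0,1]$. Then $(\mu,\sigma^2,\tau^3)\to(\kappa,\kappa/2,\kappa/3)$. Also, locally uniformly for $\xi\ge\pi$,
$$\sum_jp_jq_j(1-\cos\xi t_j)\to\kappa\int_0^\xi\frac{1-\cos u}u\,du>\kappa .$$
By the second inequality in (11), the system is eventually $\kappa$-good.

For general $g$, (2) gives
$$\sum_{z^u\le\varpi<z^v}g(\varpi)\le\kappa\log(v/u)+o(1)\quad(0<u<v),\qquad\sum_{\varpi<w}g(\varpi)\log\varpi\ll\log w .$$
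So every sequence $z\to\infty$ has a subsequence along which $\nu_z$ converges to a measure $\nu\le\kappa\,dt$. Adjoin coordinates with small probabilities whose contribution to $\nu_z$ tends to $\kappa\,dt-\nu$. The enlarged systems are eventually $\kappa$-good. For $s=2\kappa+a(\kappa/3)^{1/3}$, Theorem 3(a) now gives
$$F_\kappa(s)\le1+\Theta(a)+o(1),\qquad f_\kappa(s)\ge1-\Theta(a)-o(1)\qquad(\kappa\to\infty).$$
In particular, if $a>-c_*$, then $f_\kappa(s)>0$ for all large $\kappa$.

For the reverse inequalities, take any $g$ satisfying (2) with $\sum_{\varpi<z}g(\varpi)\log\varpi\sim\kappa\log z$. One example is $g(\varpi)=\kappa/\varpi$ for $\varpi>4\kappa$, and $g(\varpi)=0$ otherwise. Then $\nu_z\to\kappa\,dt$ with nothing adjoined. The laws supplied by Theorem 3 extend to any deleted primes by operation 1. Part (a) gives the reverse inequalities. Part (b) gives $f_\kappa(s)=0$ when $a<-c_*$ and $\kappa$ is large. ∎

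**Remark on remainders.** Selberg formulates the problem for weighted sequences with $|\mathcal A_d|=Xg(d)+R_d$ and $|R_d|\le dg(d)$. Both bounds on $\beta_\kappa$ hold in that formulation too.

Let $\lambda$ be a lower bound sieve with nonnegative main term, and let $F=1*\lambda$. Then $\mathbb E|F|\le2V(z)$, so $\sum_{n\mid P(z)}|F(n)|g(n)\le2$. Möbius inversion gives $\sum_d|\lambda_d|g(d)\le2/V(z)$. The remainders therefore contribute at most $2z^s/V(z)$, which is negligible when $X\ge z^{s+\varepsilon}$.

Conversely, take $X=z^s$ and the weights $X\mathbb Q$ from Theorem 3(b). Then $R_d=0$ for $d\le X$, and $|R_d|\le Xg(d)\le dg(d)$ for $d>X$. Yet the sifted sum is zero.
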